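\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tot}{Tot}

\title{On the upper bound conjecture for $(\le k)$-sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
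We prove that, in every dimension $d$ and for every $k<n/2$, the number of $(\le k)$-sets of $n$ points in $\R^d$ is largest for the vertices of a neighborly polytope. This settles the conjecture of Eckhoff, Linhart and Welzl in its form for $(\le k)$-sets. The bound holds for all simple arrangements of hemispheres, and coneighborly arrangements attain the opposite extreme. Our approach reads a bound on the level as a sparsity constraint. Its local data resemble the attachment of multiple cells, which L\"ammel and Shikhman found in the Morse theory of sparsity constrained optimization. We weight the cells by polynomials so that at most one class is attached at each critical event. A Frobenius argument in characteristic two shows that attached classes never cancel. The outcome is a Morse relation which identifies the slack in the conjectured inequality with the dimension of a vector space.
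\end{abstract}

\section{Introduction}

Consider $n$ points in $\R^d$. A $j$-set is a subset of $j$ points which a hyperplane strictly separates from the others. A $(\le k)$-set is a $j$-set with $1\le j\le k$. We are concerned with the following conjecture:
\[
\mbox{UBC:}\quad
\begin{array}{l}
\mbox{for } k\le \lfloor (n-d-2)/2\rfloor \mbox{ the number of $(\le k)$-sets is largest}\\
\mbox{for the vertex set of a neighborly polytope.}
\end{array}
\]
It goes back to Eckhoff \cite[Conjecture 9.8]{eckhoff}, Linhart \cite{linhart} and Welzl \cite{welzl}, who independently proposed to extend McMullen's Upper Bound Theorem \cite{mcmullen} to higher levels. The wording above follows \cite{sw1}. In the language of arrangements, UBC counts full-dimensional faces of level at most $k$. The general Eckhoff--Linhart--Welzl conjecture makes the same prediction for faces of each codimension.

The planar case is due to Alon and Gy\H{o}ri \cite{alon} and Peck \cite{peck}. Welzl \cite{welzl} treated point sets in $\R^3$, and showed that the version for $(\le k)$-facets is there equivalent to a case of the Generalized Lower Bound Theorem. In arbitrary dimension, random sampling gives the right order of growth, with a constant depending on $d$, see \cite{clarkson}. Wagner \cite{wagner} proved the version for vertices of arrangements up to a factor of four. Recently, Streltsova and Wagner \cite{sw1,sw2} studied how the face numbers change under continuous motion, and settled the case $n=d+4$. The general conjecture is stated as open in \cite{hubard}.

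A related picture appears in optimization. L\"ammel and Shikhman \cite{ls} developed Morse theory on the set of vectors with few non-zero entries. They observed that the set below a stationary point looks locally like a skeleton of a simplex. Hence, a binomial number of cells is attached at once, and a Morse relation follows by adding up these local contributions. A point of an arrangement has level at most $k$ if its vector of constraint violations has at most $k$ non-zero entries. Thus, the same skeleta appear in UBC. We proceed as follows.

\begin{itemize}
\item[1.] We weight the faces of an arrangement by polynomials and define its Morse number. The weights give Koszul complexes, analogous to the skeleta from \cite{ls}. A product with a torus lets us treat all regions of level between $k$ and $n-k$ at once.
\item[2.] We show that the cohomology classes of these central regions vanish, see Proposition \ref{prop:van}. This is the step of hard Lefschetz type.
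\item[3.] We move the arrangement and prove a cell-attachment theorem for its critical events. The binomial multiplicities combine to zero or one, see Lemma \ref{lem:normal} and Remark \ref{rem:mult}.
\item[4.] We deduce a Morse relation and, from it, UBC for all $n$, $d$ and all $k<n/2$, see Theorem \ref{thm:main} and Corollary \ref{cor:sets}. Faces of codimension one are covered if $d$ is even. The remaining codimensions, in particular the version for $(\le k)$-facets, are not settled here.
\end{itemize}

Several tools are borrowed. The labelling of faces is that of Novik, Postnikov and Sturmfels \cite{nps}. Resolutions supported on a torus appear in \cite{bps}. The use of squares and of parity in characteristic two is due to Papadakis and Petrotou \cite{pp}, see also \cite{app}, and parameters on the moment curve are used for this purpose in \cite{ahopp}. The bookkeeping by mutations is taken from \cite{aahsw,sw2}.

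Section \ref{sec:levels} collects the facts on arrangements that we need. The weighted chains are constructed in Section \ref{sec:chains}, and the vanishing result is proved in Section \ref{sec:frob}. Section \ref{sec:global} contains the Morse theory and the proof of UBC.

We write $[n]=\{1,\ldots,n\}$. For a vector space $U$ over a field $\F$, the ring of polynomial functions on $U$ is $\F[U]$, and $\F[U]_j$ is its part of degree $j$. In every complex, chains of dimension $j$ have cohomological degree $-j$.

\section{Levels and mutations}
\label{sec:levels}

Let $V=(v_1,\ldots,v_n)$ be a configuration of vectors in $\R^r$, with $n>r$. All configurations are in general position, i.\,e. any $r$ of the vectors are linearly independent. We put
\[
d=r-1,\qquad m=n-r.
\]
The great spheres $v_i^\perp$ cut $S^d$ into faces. A face $\sigma$ is determined by the sets
\[
N(\sigma)=\{i \mid \langle v_i,u\rangle<0\},\qquad P(\sigma)=\{i\mid \langle v_i,u\rangle>0\},\qquad u\in\sigma .
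\]

\begin{definition}[Level]
The level of a face $\sigma$ is $|N(\sigma)|$. Faces of dimension $d$ are called regions. We denote by $f_j(V)$ the number of regions of level $j$, and put $f_{\le k}=f_0+\cdots+f_k$.
\end{definition}

For points $w_i\in\R^d$ we take $v_i=(1,w_i)$. The $j$-sets are then the sets $N(\sigma)$ of the regions of level $j$.

\begin{definition}[Neighborliness, \cite{sw2}]
$V$ is neighborly if every set of at most $\lfloor d/2\rfloor$ indices is the zero set of a face of level zero. It is coneighborly if every face has level at least $m/2$.
\end{definition}

The Gale dual $V^*$ is a configuration of $n$ vectors in $\R^m$, in general position, whose row space is the orthogonal complement of the row space of $V$. It is coneighborly if and only if $V$ is neighborly, see \cite{sw2}. The cyclic configuration $v_i=(1,i,\ldots,i^d)$ is neighborly. Hence, both types exist for all $n>r$.

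\begin{lemma}[Gale duality]
\label{lem:gale}
For all $j$ it holds that $f_j(V)+f_j(V^*)=\binom nj$.
\end{lemma}

\begin{proof}
Let $L\subset\R^n$ be the row space of $V$. We show that every open orthant meets exactly one of $L$ and $L^\perp$. By orthogonality it cannot meet both. If it misses $L$, separation gives a non-zero vector of $L^\perp$ in its closure. The zero entries of this vector correspond to at most $m-1$ vectors of $V^*$, and these are linearly independent. Hence, we can perturb it within $L^\perp$ into the open orthant.
\end{proof}

For $r\ge2$, any two configurations with the same $n$ and $r$ are joined by a generic motion. Along it the faces change finitely often, each time by a \emph{mutation}, see \cite{sw2}. A mutation from $V$ to $V'$ is described by a partition
\[
[n]=N\sqcup P\sqcup Y\sqcup Z,\qquad |Y|+|Z|=r,\quad |N|+|P|=m.
\]
A simplicial region $\sigma$ of $V$, bounded by the spheres indexed by $Y\cup Z$, shrinks to a point $w$ with negative set $N$ and positive set $P$. Then it reappears as a simplicial region $\sigma'$ of $V'$. Here
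\begin{equation}
\label{eq:mut}
N(\sigma)=N\cup Y,\quad P(\sigma)=P\cup Z,\qquad N(\sigma')=N\cup Z,\quad P(\sigma')=P\cup Y.
\end{equation}
The same happens at the antipode. The faces of $V$ outside the closures of $\pm\sigma$ and the faces of $V'$ outside the closures of $\pm\sigma'$ have the same sign vectors. Mutations will be our critical events.

\section{Weighted chains}
\label{sec:chains}

The next assumption is in force up to and including Theorem \ref{thm:mrel}.

\begin{assumption}
\label{ass}
It holds that $r\ge2$, $m\ge1$ and $0\le k\le n/2-1$.
\end{assumption}

We call a region \emph{central} if its level lies strictly between $k$ and $n-k$. We fix the integers
\[
c=n-2k-2,\quad D=d+c,\quad
a=\left\lceil \tfrac D2\right\rceil,\quad b=\left\lfloor \tfrac D2\right\rfloor,\quad
p=\left\lfloor \tfrac{m-1}2\right\rfloor,\quad q=\left\lfloor \tfrac m2\right\rfloor .
\]
Since $D$ and $m$ have opposite parity, we get
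\begin{equation}
\label{eq:num}
a+b=D,\qquad p+q=m-1,\qquad p+a+1=n-k-1 .
\end{equation}

\subsection{Labelled faces}

A face $\sigma$ of $S^d$ gets the bidegree $(|N(\sigma)|,|P(\sigma)|)$. Each facet of $\sigma$ arises by turning one sign, say the $i$-th, into zero. We label this incidence by $x_i$ if $i\in N(\sigma)$, and by $y_i$ if $i\in P(\sigma)$.

Next, let $I=\{n+1,\ldots,n+c+1\}$ and consider the $c$-dimensional torus
\[
\mathbb T=\Big\{\theta\in\R^I \,\Big|\, \sum_j\theta_j=\tfrac12\Big\}\Big/\Big\{\theta\in\Z^I\,\Big|\,\sum_j\theta_j=0\Big\}.
\]
The walls $\theta_j\in\Z$ cut it into faces $[J,i]$, where $\emptyset\ne J\subset I$ and $0\le i\le |J|-1$. On $[J,i]$ the non-integer coordinates are those in $J$, and their fractional parts add up to $i+\frac12$. This face has dimension $|J|-1$, and we give it the bidegree $(i,|J|-1-i)$. Its facets are the faces $[J\setminus j,i-1]$ with label $x_j$ and the faces $[J\setminus j,i]$ with label $y_j$, for $j\in J$, as far as they are defined.

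The product $X=S^d\times\mathbb T$ is a closed manifold of dimension $D$. Its faces inherit the labels, and the bidegrees of the factors are added. The bidegree $(p_\sigma,q_\sigma)$ of a face $\sigma$ of $X$ satisfies
\begin{equation}
\label{eq:deg}
p_\sigma+q_\sigma=m+1+\dim\sigma .
\end{equation}
Every face of dimension $D-1$ has exactly two incidences with faces of dimension $D$. They are labelled $x_i$ and $y_i$, with the same $i$.

Let $\F$ be the algebraic closure of $\F_2(t_1,\ldots,t_{n+c+1})$, where the $t_i$ are independent variables. Let $U_j$ be the space of polynomials of degree at most $j$ in $\F[\tau]$. The ring $R=\F[U_a\times U_b]$ is the polynomial ring in the coefficients of $\alpha\in U_a$ and $\beta\in U_b$. We give these the bidegrees $(1,0)$ and $(0,1)$, and assign to the labels the values
\begin{equation}
\label{eq:labels}
x_i=\alpha(t_i^2),\qquad y_i=t_i\,\beta(t_i^2),\qquad i\in[n]\cup I .
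\end{equation}

\begin{definition}[Weighted chains]
The complex $\E=\E(V)$ of free bigraded $R$-modules has a generator $[\sigma]$ of bidegree $(p_\sigma,q_\sigma)$ for each face $\sigma$ of $X$. The boundary of $[\sigma]$ is the sum of its facets, each multiplied by its label.
\end{definition}

We have $\partial^2=0$, since an incidence of codimension two factors in exactly two ways, with the same two labels, and $\F$ has characteristic two. Moreover, $\E=\mathcal S(V)\otimes_R\T$, where $\mathcal S(V)$ and $\T$ are the analogous complexes of $S^d$ and $\mathbb T$. The complex $\T$ is of Buchsbaum--Rim type, cf. \cite[Appendix A2.6]{eisenbud}.

\begin{lemma}[Exactness on the torus]
\label{lem:torus}
The fibre of $\T$ is exact at every point $(\alpha,\beta)$ where the vectors $x=(x_j)_{j\in I}$ and $y=(y_j)_{j\in I}$ are linearly independent.
\end{lemma}

\begin{proof}
Let $W_l$ be the dual of the space of binary forms of degree $l$, with $W_{-1}=0$. The chains of dimension $l$ form the space $\Lambda^{l+1}\F^I\otimes W_l$. The boundary is $\iota_x\otimes\partial_1+\iota_y\otimes\partial_2$, where $\iota$ denotes contraction and $\partial_1,\partial_2$ are dual to the multiplications by the two variables. Choose a basis of $\F^I$ in which $x$ and $y$ are the first two coordinate functionals. The complex then splits into copies of $W_{l+1}\to W_l^2\to W_{l-1}$ with $l\ge0$. Each is dual to the Koszul complex of the two variables in the positive degree $l+1$, and hence exact.
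\end{proof}

\subsection{Morse number}

Let $\fa$ and $\fb$ be the ideals of $R$ generated by the coefficients of $\alpha$ and of $\beta$, respectively, and let $\fm=\fa+\fb$. For a bounded complex $\mathcal F$ of bigraded modules and $\fc\in\{\fa,\fb,\fm\}$ we write
\[
G^i_\fc(\mathcal F)=H^i_\fc(\mathcal F)_{(p,q)}
\]
for the part of bidegree $(p,q)$ of its local hypercohomology. The facts on local cohomology used below can be found in \cite{24h}.

The local cohomology of a free module of rank one is concentrated in the degree given by the number of variables of $\fc$. It has a basis of Laurent monomials with negative exponents in all variables of $\fc$, and non-negative exponents in the others. If the generator has bidegree $(p',q')$, this and (\ref{eq:num}) give:
\begin{itemize}
\item[] L1: $G^*_\fb=0$ if $p'>p$, and $G^*_\fa=0$ if $q'>q$.
\item[] L2: if $p'+q'\le m+D+1$, then $G^*_\fm=0$ unless equality holds and $p'=n-k-1$. In that case $G^{D+2}_\fm$ is one-dimensional.
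\end{itemize}

\begin{definition}[Morse number]
The Morse number of $V$ is $\mu(V)=\dim_\F G^1_\fb(\E(V))$.
\end{definition}

By L1, only faces of level at most $p$ contribute to $G^*_\fb(\E)$. So the Morse number is an invariant of the weighted chains on the sparsity constrained set
\[
\left\{u\in S^d \,\middle|\, \left\|\left(\min\{\langle v_i,u\rangle,0\}\right)_{i\in[n]}\right\|_0\le p\right\},
\]
where $\|\cdot\|_0$ counts non-zero entries. For coneighborly $V$ this set is empty, and $\mu(V)=0$.

By L2 and (\ref{eq:deg}), the space $G^2_\fm(\E)$ has a basis indexed by the $D$-dimensional faces $\sigma$ with $p_\sigma=n-k-1$. These are the products $T\times[I,i]$ with $|N(T)|+i=n-k-1$ and $0\le i\le c$. There is exactly one for each central region $T$ of $S^d$. The corresponding basis vector is
\begin{equation}
\label{eq:eT}
e_T=\frac{[\sigma]}{\alpha_0\cdots\alpha_a\,\beta_0\cdots\beta_b},
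\end{equation}
where $\alpha_i$ and $\beta_i$ denote the coefficients of $\alpha$ and $\beta$.

\section{Vanishing of central classes}
\label{sec:frob}

The aim of this section is the following result.

\begin{proposition}[Central classes]
\label{prop:van}
The natural map $\iota: G^2_\fm(\E)\to G^2_\fb(\E)$ is zero.
\end{proposition}

For the proof we enlarge the ring. Let $\tilde R=\F[U_{D+1}\times U_{D+1}]$, with points $(\tilde\alpha,\tilde\beta)$ and corresponding ideals $\tilde\fa$ and $\tilde\fb$. Let $\tilde\E$ be the complex of $X$ over $\tilde R$ with the labels $x_i=\tilde\alpha(t_i)$ and $y_i=\tilde\beta(t_i)$. The substitution
\begin{equation}
\label{eq:sub}
\tilde\alpha=\alpha(\tau^2),\qquad \tilde\beta=\tau\,\beta(\tau^2)
\end{equation}
turns these labels into (\ref{eq:labels}). It therefore induces a map
\[
\psi: G^2_{\tilde\fb}(\tilde\E)\to G^2_\fb(\E).
\]
By the choice of $a$ and $b$, the polynomials in (\ref{eq:sub}) run exactly through the even and the odd part of $U_{D+1}$, respectively.

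\begin{lemma}[Lifting]
\label{lem:lift}
The element $\iota\left(\sum_T e_T\right)$, where $T$ runs through the central regions, lies in the image of $\psi$.
\end{lemma}

\begin{proof}
Let $\gamma_0,\ldots,\gamma_{D+1}$ be the coefficients of $\tilde\alpha+\tilde\beta$. They are independent linear forms, and we denote the ideal they generate by $\fc$. Let $[X]$ be the sum of all $D$-dimensional faces. The coefficients of $\partial[X]$ in $\tilde\E$ have the form $x_i+y_i=(\tilde\alpha+\tilde\beta)(t_i)$, so they lie in $\fc$. Hence,
\[
\tilde\omega=\frac{[X]}{\gamma_0\cdots\gamma_{D+1}}
\]
is a cycle and defines a class in $H^2_\fc(\tilde\E)$. Under (\ref{eq:sub}) the $\gamma_j$ become the $\alpha_i$ and the $\beta_i$. Thus, $\tilde\omega$ is mapped to
\[
\omega=\frac{[X]}{\alpha_0\cdots\alpha_a\,\beta_0\cdots\beta_b}\in H^2_\fm(\E).
\]
By (\ref{eq:eT}), the component of $\omega$ of bidegree $(p,q)$ is $\sum_T e_T$.

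Modulo $\tilde\fa^{p+1}$ the ideals $\fc$ and $\tilde\fb$ have the same radical. So do $\fm$ and $\fb$ modulo $\fa^{p+1}$. We obtain a commutative square
\[
\begin{array}{ccc}
H^2_\fc(\tilde\E)&\longrightarrow&H^2_{\tilde\fb}(\tilde\E/\tilde\fa^{p+1}\tilde\E)\\[1ex]
\downarrow&&\downarrow\\[1ex]
H^2_\fm(\E)&\longrightarrow&H^2_\fb(\E/\fa^{p+1}\E).
\end{array}
\]
The bottom map and the right map preserve bidegrees. In bidegree $(p,q)$ the two quotients have no effect, so these maps are $\iota$ and $\psi$ there. The assertion follows by taking the $(p,q)$-component of the image of $\tilde\omega$ in the upper right corner.
\end{proof}

\begin{lemma}[Frobenius]
\label{lem:frob}
The map $\psi$ is zero.
\end{lemma}

\begin{proof}
For $a',b'\ge0$ and families $u=(u_i)$, $\lambda=(\lambda_i)$ in $\F$, consider the complex of $X$ over $\F[U_{a'}\times U_{b'}]$ with the labels $x_i=\alpha(u_i)$ and $y_i=\lambda_i\beta(u_i)$. We denote its group $G^2_\fb$ by $G(a',b';u,\lambda)$. The substitution (\ref{eq:sub}) can be done in two stages, so that $\psi$ factors as
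\[
G(D+1,D+1;t,1)\longrightarrow G(2a,2b;t,t)\stackrel{\psi_0}{\longrightarrow}G(a,b;t^2,t).
\]
Here $\psi_0$ is induced by $(\alpha,\beta)\mapsto(\alpha(\tau^2),\beta(\tau^2))$. We show that the dual of $\psi_0$ is a Frobenius map, and that it vanishes for this reason.

\emph{Step 1: a finite model.} By (\ref{eq:deg}) and (\ref{eq:num}), the weighted chains vanish in bidegree $(p,q)$. Hence, the comparison of local and sheaf cohomology identifies $G(a',b';u,\lambda)$ with the first hypercohomology group of the complex of sheaves
\[
\bigoplus_\sigma \F[U_{a'}]_{p-p_\sigma}\otimes\mathcal O(q-q_\sigma)
\]
on the projective space $\mathbb P(U_{b'})$. Fix $L$ with $q-q_\sigma+L\ge0$ for all $\sigma$, and distinct $z_1,\ldots,z_L\in\F$. The hyperplanes $\beta(z_l)=0$ are in general position. For $J\subset[L]$ their intersection $\Pi_J$ is empty if $|J|>b'$. Otherwise we identify it with $\mathbb P(U_{b'-|J|})$ by writing $\beta=\beta'\prod_{l\in J}(\tau+z_l)$. For $j+L\ge0$ we have the acyclic resolution
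\[
0\to\mathcal O(j)\to\mathcal O(j+L)\to\bigoplus_{|J|=1}\mathcal O_{\Pi_J}(j+L)\to\bigoplus_{|J|=2}\mathcal O_{\Pi_J}(j+L)\to\cdots,
\]
whose first map is the multiplication by $\prod_l\beta(z_l)$ and whose other maps are restrictions. Thus, $G(a',b';u,\lambda)$ is the first cohomology group of a complex with the terms
\begin{equation}
\label{eq:model}
\F[U_{a'}]_{p-p_\sigma}\otimes\F[U_{b'-|J|}]_{q-q_\sigma+L}\quad\mbox{in degree } |J|-\dim\sigma .
\end{equation}

\emph{Step 2: dualization.} For $\alpha\in U_i$ and $\pi\in U_j$, the resultant $\Res(\alpha,\pi)$ is a form of degree $j$ in $\alpha$ and of degree $i$ in $\pi$. It is multiplicative in both arguments, and we have $\Res(\tau+z,\pi)=\pi(z)$ and $\Res(\alpha,\tau+z)=\alpha(z)$. It defines a linear map from the dual of $\F[U_i]_j$ to $\F[U_j]_i$, which sends the evaluation at $\alpha$ to $\Res(\alpha,\cdot)$. This map is onto, because the products $\pi(\xi_1)\cdots\pi(\xi_i)$ with $\xi_1,\ldots,\xi_i\in\F$ span $\F[U_j]_i$. By equality of dimensions it is bijective. This is Hermite reciprocity.

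For each face $\sigma$ we define the ring
\[
A_\sigma=\F[U_{p-p_\sigma}\times U_{q-q_\sigma+L}][s]
\]
if $p_\sigma\le p$, and $A_\sigma=0$ otherwise. Its elements are polynomials in $(\pi,\rho,s)$, graded by the three degrees. Let $K_\sigma$ be the Koszul complex over $A_\sigma$ with generators $\epsilon_1,\ldots,\epsilon_L$ of degree $(0,1,0)$ and $\partial\epsilon_l=\rho(z_l)$. For a facet $\sigma'$ of $\sigma$ we define $K_{\sigma'}\to K_\sigma$ by the substitutions
\[
\begin{array}{ll}
\pi\mapsto(\tau+u_i)\pi&\mbox{for the label }x_i,\\[0.5ex]
\rho\mapsto(\tau+u_i)\rho,\quad s\mapsto\lambda_i s,\quad \epsilon_l\mapsto(z_l+u_i)\epsilon_l&\mbox{for the label }y_i.
\end{array}
\]
These substitutions commute, so they define a cellular sheaf $K(u,\lambda,z)$ of complexes on $X$.

The reciprocity identifies the dual of the term (\ref{eq:model}) with the coefficient space of $\epsilon_J=\prod_{l\in J}\epsilon_l$ in $K_\sigma$, in degree $(a',b',1)$. Explicitly, the evaluation at $(\alpha,\beta')$ corresponds to
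\begin{equation}
\label{eq:span}
\Res(\alpha,\pi)\,\Res(\beta',\rho)\,s\,\epsilon_J .
\end{equation}
By the rules for the resultant, the restrictions in Step 1 are dual to the Koszul differential, and the multiplications by $x_i$ and $y_i$ are dual to the substitutions above. Therefore,
\[
G(a',b';u,\lambda)^*=\mathbb H^{-1}\big(X,K(u,\lambda,z)\big)_{(a',b',1)} .
\]

\emph{Step 3: identification of the map.} We use the points $z_l$ for the source of $\psi_0$, and the points $z_l^2$ for its target. The two resolutions in Step 1 then restrict to one another. If $\beta=\beta'\prod_{l\in J}(\tau+z_l^2)$, then
\[
\beta(\tau^2)=\Big(\beta'(\tau^2)\prod_{l\in J}(\tau+z_l)\Big)\prod_{l\in J}(\tau+z_l).
\]
Hence, the dual of $\psi_0$ is induced by the map which sends (\ref{eq:span}) to
\begin{equation}
\label{eq:image}
\Res\big(\alpha(\tau^2),\pi\big)\,\Res\big(\beta'(\tau^2),\rho\big)\prod_{l\in J}\rho(z_l)\;s\,\epsilon_J .
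\end{equation}
Put $K=K(t,\sqrt t,z)$. Taking square roots of all coefficients gives an additive isomorphism from $K(t^2,t,z^2)$ to $K$. Replacing $s$ by $s^2$ identifies the part of degree $(2a,2b,1)$ of $K(t,t,z)$ with the part of degree $(2a,2b,2)$ of $K$. Further, $\alpha(\tau^2)$ is the square of the polynomial whose coefficients are the square roots of those of $\alpha$, and likewise for $\beta'$. So, under these identifications, the map from (\ref{eq:span}) to (\ref{eq:image}) is the restriction of
\[
\phi:K\to K,\qquad \phi(g\,\epsilon_J)=g^2\prod_{l\in J}\rho(z_l)\;\epsilon_J,\qquad g\in A_\sigma .
\]
It remains to show that $\phi$ acts as zero on $\mathbb H^{-1}(X,K)$.

\emph{Step 4: the Frobenius map kills $\mathbb H^{-1}$.} Let the $\Z^L$-graded ring $\Lambda=\F_2[\zeta_1,\ldots,\zeta_L]$ act on $A_\sigma$ by $\zeta_l\mapsto\rho(z_l)$. Then $K_\sigma=A_\sigma\otimes_\Lambda K(\zeta)$, where $K(\zeta)$ is the Koszul resolution of $\F_2$. The map $\phi$ comes from the Frobenius map of $A_\sigma$ and the analogous map $\phi$ on $K(\zeta)$.

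The bar construction $B_\bullet$, with $B_j=\Lambda^{\otimes(j+1)}$, is a simplicial commutative ring whose chain complex is another graded free resolution of $\F_2$ over $\Lambda$. Choose a graded homotopy equivalence $h:B_\bullet\to K(\zeta)$, and let $\mathrm{Fr}$ denote squaring. The chain maps $h\circ\mathrm{Fr}$ and $\phi\circ h$ are semilinear over the Frobenius map of $\Lambda$, double the multidegree, and lift the identity of $\F_2$. By the comparison theorem for resolutions they are homotopic, through a homotopy which is also semilinear and doubles the multidegree. The structure maps of our sheaf only rescale the $\zeta_l$. Hence, all these maps extend to maps of sheaves after tensoring with $A_\sigma$. We may thus replace $K$ by the sheaf of simplicial commutative rings $\mathcal A_\sigma=A_\sigma\otimes_\Lambda B_\bullet$, and $\phi$ by squaring.

The cochains of the barycentric subdivision of $X$ with values in $\mathcal A$ form a cosimplicial simplicial commutative ring $C$. Its total complex computes $\mathbb H^*(X,\mathcal A)$. For any cosimplicial simplicial abelian group, $\pi_1$ of the totalization is naturally isomorphic to the first homology group of the total complex, see \cite[Section 2]{bousfield}. Therefore,
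\[
\mathbb H^{-1}(X,\mathcal A)=\pi_1(\Tot C).
\]
Now $\Tot C$ is a simplicial commutative ring under the pointwise operations, and squaring on $\mathcal A$ induces squaring on $\Tot C$. Squaring kills $\pi_1$ of any simplicial commutative $\F_2$-algebra, cf. \cite[Proposition 11.6]{bhatt}. Indeed, let $\xi$ be a $1$-simplex whose two faces are zero. The product of its two degeneracies is a $2$-simplex with the faces $0$, $\xi^2$ and $0$. Hence, $\xi^2$ represents zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:van}]
Lemmas \ref{lem:lift} and \ref{lem:frob} give $\sum_T\iota(e_T)=0$. We separate the summands by parity. Put
\[
\F_0=\F_2(t_1^2,\ldots,t_n^2,t_{n+1},\ldots,t_{n+c+1}),\qquad t^P=\prod_{i\in P}t_i\quad\mbox{for }P\subset[n].
\]
Divide each generator of $\E$ by $t^P$, where $P$ is the positive set of its spherical factor. This removes the factor $t_i$ from $y_i$ for $i\in[n]$. In the new basis the complex $\E$ is defined over $\F_0$. Hence, $\iota$ arises by extension of scalars from an $\F_0$-linear map, whose domain has the basis $e_T/t^{P(T)}$. We have
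\[
\sum_T t^{P(T)}\,\iota\big(e_T/t^{P(T)}\big)=0 .
\]
Distinct regions have distinct positive sets, and the monomials $t^P$ are linearly independent over $\F_0$. So $\iota(e_T)=0$ for every central region $T$.
\end{proof}

\section{Global results}
\label{sec:global}

We now follow the Morse number along a generic motion. First, we compute what is attached at a single simplex. For a partition $[n]=N\sqcup P\sqcup Y\sqcup Z$ with $|Y|+|Z|=r$, let $\mathcal K(N,P,Y,Z)$ be the Koszul complex over $R$ of the forms $x_i$, $i\in Y$, and $y_i$, $i\in Z$. Its generator of dimension zero is placed in bidegree $(|N|,|P|)$. We put
\[
\Q=\Q(N,P,Y,Z)=\mathcal K(N,P,Y,Z)\otimes_R\T .
\]

\begin{lemma}[Normal Morse data]
\label{lem:normal}
The maps $G^i_\fm(\Q)\to G^i_\fb(\Q)$ are surjective, and $G^i_\fb(\Q)=0$ for $i\ne1$. Moreover,
\[
\dim G^1_\fb(\Q)=
\begin{cases}
1,&\mbox{if } |N|\le p \mbox{ and } k<|N|+|Y|<n-k,\\
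0,&\mbox{otherwise.}
\end{cases}
\]
\end{lemma}

\begin{proof}
If $|N|>p$, then $G^*_\fb(\Q)=0$ by L1. So let $|N|\le p$, and hence $|P|>q$.

We claim that the fibre of $\Q$ is exact at every point with $\alpha\ne0$ and $\beta\ne0$. Suppose that it is not. Then $x_i=0$ for $i\in Y$ and $y_i=0$ for $i\in Z$. By Lemma \ref{lem:torus}, there is also $(\nu_1,\nu_2)\ne0$ with $\nu_1x_j+\nu_2y_j=0$ for all $j\in I$. Thus, the non-zero polynomial
\[
\gamma=\nu_1\,\alpha(\tau^2)+\nu_2\,\tau\beta(\tau^2)
\]
vanishes at the $c+1$ points $t_j$, $j\in I$. Since $\alpha$ and $\beta$ are non-zero, we have $|Y|\le a$ and $|Z|\le b$. The polynomial $\gamma$ is a linear combination of
\[
\tau^{2l}\prod_{i\in Y}(\tau^2+t_i^2),\quad 0\le l\le a-|Y|,\qquad\mbox{and}\qquad
\tau^{2l+1}\prod_{i\in Z}(\tau^2+t_i^2),\quad 0\le l\le b-|Z|.
\]
These are $a+b-r+2=c+1$ linearly independent polynomials with coefficients in $\F_2(t_1,\ldots,t_n)$. The $t_j$, $j\in I$, are algebraically independent over this field. Hence, the square matrix of the values of these polynomials at the $t_j$ is nonsingular. This contradicts $\gamma\neq0$, and the claim is proved.

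The cohomology of $\Q$ is therefore supported in the zero set of $\fa\cap\fb$, so that $R\Gamma_{\fa\cap\fb}\Q=\Q$. The Mayer--Vietoris triangle reads
\[
R\Gamma_\fm\Q\longrightarrow R\Gamma_\fa\Q\oplus R\Gamma_\fb\Q\longrightarrow\Q .
\]
Because $|P|>q$, both $\Q$ and $R\Gamma_\fa\Q$ vanish in bidegree $(p,q)$. Hence, $G^i_\fm(\Q)\to G^i_\fb(\Q)$ is an isomorphism for all $i$.

A generator of $\Q$ of dimension $j$ has total degree $m+j$, and $j\le r+c=D+1$. By L2, only those with $j=D+1$ contribute to $G^*_\fm(\Q)$, and they do so in degree $(D+2)-(D+1)=1$. There are $c+1$ of them, and their first degrees are $|N|+|Y|+i$ for $0\le i\le c$. One of these numbers equals $n-k-1$ if and only if $k<|N|+|Y|<n-k$.
\end{proof}

\begin{remark}[Multiplicities]
\label{rem:mult}
By \cite[Lemma 1]{ls}, passing the stationary point of a sum of $l$ coordinates, of which at most $\kappa$ may be non-zero, attaches $\binom{l-1}{\kappa}$ cells. This is the dimension, in degree $\kappa$, of the Koszul homology of $l$ non-zero linear forms in one variable. With $a+1$ variables and $l>a$ forms in general position it becomes $\binom{l-a-1}{\kappa}$. For $c=0$, $|Y|>a$ and $\kappa=p-|N|\ge0$, a direct computation with the two groups of variables gives
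\[
\dim G^*_\fb(\Q)=\binom{|Y|-a-1}{\kappa}\binom{\kappa}{|Y|-a-1}.
\]
The first factor is the multiplicity of attached cells. The second comes from the local cohomology in $\beta$. Their product is one if $\kappa=|Y|-a-1$, and zero otherwise.
\end{remark}

\begin{theorem}[Cell-attachment for mutations]
\label{thm:cell}
Let $V$ and $V'$ differ by a mutation as in (\ref{eq:mut}), and put
\[
\Q_\sigma=\Q(N,P,Y,Z)\oplus\Q(P,N,Z,Y),\qquad \Q_{\sigma'}=\Q(N,P,Z,Y)\oplus\Q(P,N,Y,Z).
\]
Then
\[
\mu(V)+\dim G^1_\fb(\Q_\sigma)=\mu(V')+\dim G^1_\fb(\Q_{\sigma'}).
\]
\end{theorem}

\begin{proof}
The closures of $\sigma$ and $-\sigma$ are disjoint, since $m\ge1$. The faces in the closure of $\sigma$ correspond to the non-empty subsets of $Y\cup Z$, namely to their non-zero signs there. They span a subcomplex of $\mathcal S(V)$. This subcomplex maps to a free module $R[w]$, with $[w]$ of bidegree $(|N|,|P|)$, by sending each vertex to $[w]$ times the label of its only non-zero sign in $Y\cup Z$. The cone of this map is $\mathcal K(N,P,Y,Z)$. The same applies to $-\sigma$ and $R[-w]$.

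Let $\mathcal S^0$ be the pushout of $\mathcal S(V)$ along these two maps. It is free on $[w]$, $[-w]$ and the faces outside the closures of $\pm\sigma$. The incidences among the latter faces are determined by their sign vectors. The generator $[w]$ occurs exactly in the boundaries of those remaining edges whose sign vector arises from that of $w$ by making two entries non-zero. Its coefficient is the product of the two corresponding labels. The same holds for $[-w]$. This description is symmetric in $V$ and $V'$, so both configurations yield the same complex $\mathcal S^0$.

With $\E^0=\mathcal S^0\otimes_R\T$ we obtain a distinguished triangle $\E(V)\to\E^0\to\Q_\sigma$. Since $G^0_\fb(\Q_\sigma)=0$ by Lemma \ref{lem:normal}, it gives the exact sequence
\[
0\to G^1_\fb(\E(V))\to G^1_\fb(\E^0)\to G^1_\fb(\Q_\sigma)\stackrel{\delta}{\to}G^2_\fb(\E(V)).
\]
Again by Lemma \ref{lem:normal}, every element of $G^1_\fb(\Q_\sigma)$ comes from $G^1_\fm(\Q_\sigma)$. By naturality, the image of $\delta$ lies in the image of $\iota:G^2_\fm(\E(V))\to G^2_\fb(\E(V))$. Proposition \ref{prop:van} yields $\delta=0$. Hence,
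\[
\mu(V)+\dim G^1_\fb(\Q_\sigma)=\dim G^1_\fb(\E^0).
\]
The same argument applies to $V'$, with the same right-hand side.
\end{proof}

\begin{theorem}[Morse relation]
\label{thm:mrel}
Let Assumption \ref{ass} hold, and let $V^{\rm co}$ be any coneighborly configuration of $n$ vectors in $\R^r$. Then
\[
f_{\le k}(V)=f_{\le k}(V^{\rm co})+\mu(V).
\]
\end{theorem}

\begin{proof}
We begin with a single mutation. Put $\chi(\sigma)=1$ if $\sigma$ is central, and $\chi(\sigma)=0$ otherwise. The levels of $\sigma$ and $-\sigma$ add up to $n$. So exactly $1-\chi(\sigma)$ of these two regions have level at most $k$, and it follows that
\begin{equation}
\label{eq:count}
f_{\le k}(V)+\chi(\sigma)=f_{\le k}(V')+\chi(\sigma').
\end{equation}
Recall that $|N|+|P|=m$, and that $p$ is the largest integer below $m/2$. There are two cases.
\begin{itemize}
\item[1)] $|N|\ne|P|$. Exactly one of $|N|$ and $|P|$ is at most $p$. Lemma \ref{lem:normal} gives $\dim G^1_\fb(\Q_\sigma)=\chi(\sigma)$ and $\dim G^1_\fb(\Q_{\sigma'})=\chi(\sigma')$. By Theorem \ref{thm:cell} and (\ref{eq:count}), the numbers $\mu$ and $f_{\le k}$ change by the same amount.
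\item[2)] $|N|=|P|$. Both exceed $p$, so $\mu(V)=\mu(V')$ by Lemma \ref{lem:normal} and Theorem \ref{thm:cell}. The levels of $\sigma$ and $\sigma'$ add up to $2|N|+r=n$. Hence, $\chi(\sigma)=\chi(\sigma')$, and $f_{\le k}$ does not change either.
\end{itemize}
Thus, $f_{\le k}-\mu$ is invariant under mutations. We join $V^{\rm co}$ to $V$ by a generic motion and use $\mu(V^{\rm co})=0$.
\end{proof}

\begin{theorem}[Extremal configurations]
\label{thm:main}
Let $n>r\ge2$ and $0\le k<n/2$. Let $V$, $V^{\rm co}$ and $V^{\rm nb}$ be configurations of $n$ vectors in general position in $\R^r$, where $V^{\rm co}$ is coneighborly and $V^{\rm nb}$ is neighborly. Then
\[
f_{\le k}(V^{\rm co})\le f_{\le k}(V)\le f_{\le k}(V^{\rm nb}).
\]
\end{theorem}

\begin{proof}
If $k=(n-1)/2$, then $f_{\le k}$ is half the number of all regions. This number is invariant under mutations, so equality holds throughout.

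Let $k\le n/2-1$. The lower bound follows from Theorem \ref{thm:mrel} and $\mu(V)\ge0$. It also holds in rank one, where a coneighborly configuration has no region of level at most $k$. We may therefore apply it to $V^*$ and the coneighborly configuration $(V^{\rm nb})^*$. Lemma \ref{lem:gale} turns it into the upper bound.
\end{proof}

\begin{corollary}[Upper bound for $(\le k)$-sets]
\label{cor:sets}
Let $d\ge1$, $n\ge d+2$ and $1\le k<n/2$. Any $n$ points in $\R^d$ have at most
\[
\sum_{j=1}^k\sum_{l=1}^d\left[\binom{j-1}{\lfloor l/2\rfloor}\binom{n-j-1}{\lfloor (l-1)/2\rfloor}+\binom{j-1}{\lfloor (l-1)/2\rfloor}\binom{n-j-1}{\lfloor l/2\rfloor}\right]
\]
$(\le k)$-sets. Equality holds for every set in general position which is the vertex set of a neighborly $d$-polytope. In particular, UBC is true.
\end{corollary}

\begin{proof}
A small perturbation destroys no $j$-set, so we may assume general position. The number of $(\le k)$-sets is then $f_{\le k}(V)-1$ for $v_i=(1,w_i)$. By Theorem \ref{thm:main}, it is at most its value for the cyclic configuration, with equality for all neighborly ones.

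The regions of the cyclic configuration are the sign sequences of polynomials of degree at most $d$ that do not vanish at $1,\ldots,n$. These are the sequences with at most $d$ sign changes. A sequence with exactly $l$ changes consists of $l+1$ runs of alternating sign. Counting the possible run lengths for $j$ minus signs, with either initial sign, gives the bracket.
\end{proof}

For $d=2$ the bound is the classical value $kn$. For $d=3$ it equals $\sum_{j=1}^k\big(n+2(j-1)(n-j-1)\big)$.

\begin{corollary}[Faces of codimension one]
Let $d\geq 2$ be even, $n\ge d+2$ and $0\le k<(n-1)/2$. Among simple arrangements of $n$ hemispheres in $S^d$, the neighborly ones have the largest number of $(d-1)$-dimensional faces of level at most $k$.
\end{corollary}

\begin{proof}
The number in question is $\sum_i f_{\le k}(V/v_i)$, where $V/v_i$ is the projection of the other vectors along $v_i$. If $V$ is neighborly and $d$ is even, then every $V/v_i$ is neighborly. We apply Theorem \ref{thm:main} to each summand.
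\end{proof}

We close with a case in which both sides of the Morse relation can be read off directly.

\begin{example}[Four half-circles]
Let $r=2$, $n=4$ and $k=1$. Then $c=0$, $(a,b)=(1,0)$ and $(p,q)=(0,1)$. Each face of level zero contributes one dimension to the local cohomology, and the other faces contribute nothing. So $\mu(V)$ is the number of components of the set of level zero. If the four vectors lie in an open half-plane, this set is an arc, and $\mu(V)=1$. The levels of the regions along the circle are $0,1,2,3,4,3,2,1$, so that $f_{\le1}(V)=3$. For a coneighborly configuration they are $1,2,3,2,1,2,3,2$, so that $f_{\le1}(V^{\rm co})=2$. Theorem \ref{thm:mrel} reads $3=2+1$.
\end{example}

\end{document}
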